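\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bx}{\bar{x}}
\newcommand{\hs}{\hat{\sigma}}
\newcommand{\hY}{\hat{Y}}
\allowdisplaybreaks
\begin{document}
\title{Polar Codes are Optimal for Quantum Sources and Channels
in Almost Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider lossy compression of a memoryless quantum source using polar codes.
Korada and Urbanke showed that, for a binary symmetric source, successive
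cancellation reaches the rate-distortion bound with complexity $O(N\log N)$. In
the quantum setting each step of successive cancellation is a joint measurement
of $N$ systems, and its efficient implementation has been an open problem since
polar codes were introduced for classical-quantum channels. We give an
implementation of size $N^{O(\log\log N)}$ for arbitrary non-commuting mixed
states. As a result, the quantum-to-classical rate-distortion function of every
finite-dimensional source is approached to within $g$ with complexity
$(1/g)^{O(\log\log(1/g))}$, where generic methods are exponential in $1/g$. We
obtain the same for the Holevo capacity of every classical-quantum channel and
for the Wyner-Ziv problem with quantum side information.
\end{abstract}

\section{Introduction}
Consider a source that emits copies of a finite-dimensional quantum system $A$,
and let $\ket{\phi}_{RA}$ purify its state. An encoder measures $N$ copies of $A$
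and outputs a string of bits. A decoder maps this string to $N$ letters of a
finite alphabet. The cost of a letter $x$ is a bounded observable $\Delta_x\ge0$
on the corresponding copy of $R$. The least rate compatible with average
distortion $D$ is \cite{DHWW13}
\begin{align}\label{eq:RD}
R(D)=\min_{\{\Lambda_x\}}I(X;R),
\end{align}
where $X$ is the outcome of the measurement $\{\Lambda_x\}$ on $A$, subject to
$\sum_x\langle\phi|\Delta_x\otimes\Lambda_x|\phi\rangle\le D$. When all operators
commute this is Shannon's rate-distortion function. Achievability rests on a
random coding argument \cite{Win04}, and so gives no useful algorithm.

For classical sources the algorithmic question is well understood. Korada and
Urbanke \cite{KoU10} proved that the polar codes of Ar\i kan \cite{Ari09} attain
the bound for a binary symmetric source under successive cancellation (SC)
encoding. They also asked how the complexity grows as the gap to the bound
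shrinks. The result was extended to asymmetric models in \cite{HoY13}, and the
growth is now known to be polynomial in the inverse gap
\cite{GuX15,HAU14,GoB14,BGNRS22}.

Much of this theory has a quantum counterpart, but the algorithm does not. Wilde
and Guha \cite{WiG13} showed that polar codes achieve the symmetric Holevo
information of classical-quantum (cq) channels. Their SC decoder is a sequence of
optimal binary measurements on the whole block, and they left its implementation
open. The question was taken up in \cite{WLH13}. The same measurements are the
bottleneck in polar codes for general quantum channels \cite{ReW14}.

Special cases have been solved. For Pauli and erasure channels, classical SC
decoders suffice \cite{RDR12}. For pure output states, belief propagation with
quantum messages applies \cite{Ren17,PiR22}. Its extension to mixed states is
efficient but discards information, and in general it falls short of the Holevo
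bound \cite{MBP24}.

For general states one can use the algorithm of \cite{GLMQW22} for the pretty
good measurement, which here takes time exponential in $N$. One can also process
short blocks by brute force and add an outer code. That is polynomial in the
blocklength at a fixed gap $g$, but exponential in $1/g$. We know of no scheme
for general mixed states that avoids this exponential dependence.

We show that SC can be carried out in almost polynomial time for all states. More
precisely, every step can be performed, up to an inverse polynomial error and a
constant factor in its error probability, by a quantum circuit of size
$N^{O(\log\log N)}$. The resulting codes come within $O(N^{-\gamma})$ of
\eqref{eq:RD} and of the Holevo capacity, for some $\gamma>0$. We do not reach
polynomial size.

\section{Introduction to Polar Codes}
Logarithms are to base two. We write $\|\cdot\|$, $\|\cdot\|_1$ and
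$\|\cdot\|_2$ for the operator, trace and Hilbert-Schmidt norms. The size of a
circuit is its number of two-qubit gates, and includes any classical computation
that controls them. Constants may depend on the source or channel. Throughout,
$N=2^n$ with $n$ even, $b>0$ is an arbitrary fixed number, and
\begin{align*}
\delta_N=N^{-4b-2}.
\end{align*}

A \emph{cq source} $(X;B)$ is a family of operators $\rho_x\ge0$,
$x\in\{0,1\}^k$, on a finite-dimensional system $B$, with total trace one. Any
finite alphabet can be padded to this form. A string $\bx$ of $N$ letters
consists of $k$ bit planes of length $N$. Let
\begin{align*}
H_n=A_nG_2^{\otimes n},\qquad
G_2=\begin{bmatrix}1&0\\1&1\end{bmatrix},
\end{align*}
where $A_n$ is the bit-reversal permutation. This matrix is its own inverse over
GF(2). Multiply each plane by $H_n$ and list the results one plane after
another. Call the resulting bits $U_0,\dots,U_{kN-1}$.

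For a binary word $w$ define
\begin{align*}
\sigma(w)=\sum_{\bx}\rho_{x_0}\otimes\dots\otimes\rho_{x_{N-1}},
\end{align*}
where the sum runs over the $\bx$ whose transform begins with $w$. Given
$U_0^{i-1}=w$, guessing $U_i$ means distinguishing $\sigma(w0)$ from
$\sigma(w1)$. A \emph{test} is an operator $0\le T\le1$, and its error on a pair
$\sigma_0,\sigma_1\ge0$ is
\begin{align*}
\err(T)=\tr\sigma_0(1-T)+\tr\sigma_1T.
\end{align*}
Let $P_e(\sigma_0,\sigma_1)$ be the smallest such error. Put
$H^{(i)}=H(U_i\,|\,U_0^{i-1},B^N)$. By \eqref{eq:HP} in the Appendix,
\begin{align}\label{eq:PH}
\sum_{w\in\{0,1\}^i}P_e(\sigma(w0),\sigma(w1))\le H^{(i)}.
\end{align}
The bits that cannot be guessed reliably form the set
\begin{align*}
\cB(X;B)=\{i:H^{(i)}>\delta_N\}.
\end{align*}
The Appendix shows that, for some $\gamma=\gamma(b)>0$,
\begin{align}
|\cB(X;B)|&\le NH(X|B)+O(N^{1-\gamma}),\label{eq:bad}\\
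|\{i:H^{(i)}\ge1-\delta_N\}|&\ge NH(X|B)-O(N^{1-\gamma}).\label{eq:high}
\end{align}

The operators $\sigma(w)$ obey the usual recursion. Consider the plane in which
$w$ ends. Earlier planes are known and later planes are summed over, so each
position carries two operators from a fixed finite list. For a block of $2^m$
positions and a prefix $v$ of its transform, let $\sigma_m(v)$ be the associated
operator. If $v$ has even length, then $\sigma_m(v)$ is the tensor product of
$\sigma_{m-1}(v')$ on the first half and $\sigma_{m-1}(v'')$ on the second, where
$v'_j=v_{2j}\oplus v_{2j+1}$ and $v''_j=v_{2j+1}$. If $v$ has odd length, then
$\sigma_m(v)=\sigma_m(v0)+\sigma_m(v1)$. Hence $\sigma(w)$ is the value of a
formula of depth $n$ whose gates have the form
\begin{align}\label{eq:gate}
\sigma=\sigma_1\otimes\sigma_2+\sigma_3\otimes\sigma_4,
\end{align}
with the second term possibly zero.

\subsection{Messages and Circuits}
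A classical SC decoder passes a single likelihood ratio along each edge of this
formula. For non-commuting states no comparably small message is available. We
pass a \emph{circuit} for the operator instead.

The difficulty is that the eigenvalues of $\sigma(w)$ range over exponentially
many scales. A circuit that encodes $\sigma(w)$ with one normalization is
therefore useless. We use a kind of floating-point form,
\begin{align*}
\sigma=M4^{-E}M^\dagger,
\end{align*}
in which the exponent $E$ is an integer held in a register and the mantissa $M$
is a contraction implemented by a circuit. Sums and tensor products are easy in
this form, but each of them shrinks the mantissa. Without a correction it would
become exponentially small.

The main step, Lemma~\ref{lem:flat}, renormalizes the mantissa after every gate
and leaves $\sigma$ exactly unchanged. It does not attempt to resolve very small
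singular values of $M$. It only reduces their influence by a constant factor,
which is enough to keep it bounded over all $n$ levels. For this reason every
matrix inverted inside the recursion has a constant condition number.

\section{Main Result}
\subsection{Statement}
\begin{theorem}[Polar Codes for Quantum Sources]\label{the:main}
Fix a finite-dimensional source, a distortion measure, a feasible distortion $D$,
and $b>0$. There are $\gamma>0$ and a sequence of polar codes of length $N$ whose
rates and expected distortions satisfy
\begin{align*}
R_N\le R(D)+O(N^{-\gamma}),\qquad D_N\le D+O(N^{-b}).
\end{align*}
The encoder is a quantum circuit of size $N^{O(\log\log N)}$. The decoder is
classical and uses $O(N\log N)$ arithmetic operations.
\end{theorem}

This theorem, and those of Section~\ref{sec:beyond}, rest on the following one.

\begin{theorem}[SC with Quantum Side Information]\label{the:SC}
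For every cq source $(X;B)$ there is a quantum circuit of size
$N^{O(\log\log N)}$ which, given $B^N$ and the bits $U_i$ with $i\in\cB(X;B)$,
outputs $X^N$ with error probability $O(N^{-2b})$. It changes the joint state of
$X^N$, $B^N$ and any systems correlated with them by $O(N^{-2b})$ in trace
distance.
\end{theorem}

\subsection{Discussion}
By \eqref{eq:bad}, Theorem~\ref{the:SC} attains the optimal rate $H(X|B)$ for
lossless compression with quantum side information \cite{DeW03}. It uses
Ar\i kan's original transform and the decoding order of \cite{WiG13}. Only the
implementation of the measurements is new. No symmetry, purity or commutativity
is assumed.

As in \cite{KoU10}, the index sets and the frozen values are part of the design
of the code. We prove that good choices exist, and we do not count the cost of
finding them.

We derive Theorem~\ref{the:main} from Theorem~\ref{the:SC} in the next section,
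and prove Theorem~\ref{the:SC} in Section~\ref{sec:SC}.

\section{The Proof}\label{sec:proof}
The plan is that of \cite{KoU10}: we compare the encoder, run with random frozen
bits, to $N$ independent uses of an optimal test channel. A quantum encoder
cannot read the source and then round, so we impose the frozen values by decoding
in the conjugate basis. This use of the two bases comes from \cite{ReB08,RDR12}.

\subsection{The Source Coding Model}
Let $\{\Lambda_x\}$ attain the minimum in \eqref{eq:RD}. Performing it coherently
and keeping two copies of the outcome gives the state
\begin{align*}
\sum_x\ket{x}_X\ket{x}_{X'}\sqrt{\Lambda_x}\,\ket{\phi}_{RA}.
\end{align*}
Measuring the $k$ qubits of $X$ in the computational basis yields the cq source
$(X;R)$. Measuring them in the Hadamard basis, with outcome $V$, yields a cq
source $(V;X'A)$.

\begin{lemma}[Entropy of the Phases]\label{lem:phase}
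$H(V|X'A)=k-H(X|R)$.
\end{lemma}
\begin{IEEEproof}
The outcome $V$ is uniform. Given $V$, the state of $X'AR$ is pure and has the
original marginal on $R$. So $H(VX'A)=k+H(R)$. Without $V$, the register $X'$ is
classical, and given $X'$ the state of $AR$ is pure. So
$H(X'A)=H(X)+H(R|X)=H(XR)$. Subtracting gives the claim.
\end{IEEEproof}

Take $N$ copies, and apply the polar transform to the $kN$ qubits of $X^N$ as a
circuit of CNOT gates. On Hadamard basis labels each plane is multiplied by
$H_n^T$. We have $H_n^T=JH_nJ$, where $J$ reverses the order of the positions.
Thus the Hadamard values of the qubits, \emph{read backwards}, are the polar
transform of $N$ copies of $V$, with planes and positions taken in reverse order.
With this convention for $V$, define
\begin{align*}
F&=\{i:kN-1-i\notin\cB(V;X'A)\},\\
F'&=\cB(X),
\end{align*}
where the second set refers to the source $X$ without side information.

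Let $\ket{\Psi}$ be the state after the transform. Expand its qubits in $F$ in
each of the two bases:
\begin{align*}
\ket{\Psi}=\sum_u\ket{u}\ket{\psi_u}=\sum_v\ket{\tilde v}\ket{\chi_v}.
\end{align*}
The vectors $\psi_u$ and $\chi_v$ are not normalized, and
$\psi_u=2^{-|F|/2}\sum_v(-1)^{u\cdot v}\chi_v$.

By Theorem~\ref{the:SC}, $v$ can be computed from $(X'A)^N$ and the Hadamard
values of the qubits outside $F$. The encoder holds all of these. Run this
computation as a unitary circuit, with its ancillas included in $\psi_u$ and
$\chi_v$. Let $P_v$ be the projector that applies the circuit, selects the output
$v$, and undoes the circuit. Then
\begin{align*}
\eta:=\sum_v\|(1-P_v)\chi_v\|^2=O(N^{-2b}).
\end{align*}
The unitary $W_w=\sum_v(-1)^{w\cdot v}P_v$ has size $N^{O(\log\log N)}$: compute
$v$, apply the sign, and uncompute.

\emph{Encoding:} Let $t\in\{0,1\}^{F}$ be the frozen vector.
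\begin{itemize}
\item[(i)] Prepare $\ket{\Psi}$ from the source.
\item[(ii)] Measure the qubits in $F$, with outcome $u$.
\item[(iii)] Apply $W_{u\oplus t}$.
\item[(iv)] Measure $(X')^N$, with outcome $\bx$. Output the bits of the
transform of $\bx$ that lie in $F'\setminus F$.
\end{itemize}

\emph{Decoding:} Use $t$ on $F$ and the message on $F'\setminus F$. Recover the
remaining bits by the classical SC decoder for the distribution of $X$, and
invert the transform.

\subsection{Computation of Rate and Average Distortion}
\begin{lemma}[Rate]\label{lem:rate}
If $i\in F$, then $H(U_i\,|\,U_0^{i-1},R^N)\ge1-\delta_N$. Consequently
$F\subseteq F'$ and $|F'\setminus F|\le NI(X;R)+O(N^{1-\gamma})$.
\end{lemma}
\begin{IEEEproof}
For a qubit and two disjoint systems, the entropy of its computational value
given the first plus the entropy of its Hadamard value given the second is at
least one \cite{BCCRR10}. Apply this to qubit $i$. Let the first system be $R^N$
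with the computational values of the earlier qubits. Let the second be $(X'A)^N$
with the Hadamard values of the later ones. The second entropy is at most
$\delta_N$ because $i\in F$, which gives the first claim.

Dropping $R^N$ cannot lower the entropy, so $i\in F'$. Finally, \eqref{eq:bad}
and Lemma~\ref{lem:phase} give $|F|\ge NH(X|R)-O(N^{1-\gamma})$ and
$|F'|\le NH(X)+O(N^{1-\gamma})$.
\end{IEEEproof}

In the \emph{ideal experiment}, $\bx$ is obtained by measuring $\{\Lambda_x\}$ on
each copy, and $t$ is the restriction of its transform to $F$.

\begin{lemma}[Bound on the Trace Distance]\label{lem:TV}
If the encoder is run with a uniformly random $t$, then the joint state of
$(t,\bx,R^N)$ is within trace distance $2\sqrt\eta$ of the ideal one.
\end{lemma}
\begin{IEEEproof}
For every $w$, Parseval's identity gives
\begin{align*}
\sum_u\|W_w\psi_u-\psi_{u\oplus w}\|^2
=\sum_v\|(W_w-(-1)^{w\cdot v})\chi_v\|^2.
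\end{align*}
This is at most $4\eta$, since $W_w-(-1)^{w\cdot v}$ has norm at most two and
vanishes on the range of $P_v$. Averaging over $w=u\oplus t$, the unit vectors
\begin{align*}
2^{-\frac{|F|}2}\sum_{t,u}\ket{t}\ket{u}W_{u\oplus t}\psi_u
\quad\text{and}\quad
2^{-\frac{|F|}2}\sum_{t,u}\ket{t}\ket{u}\psi_t
\end{align*}
are at distance at most $2\sqrt\eta$. Measure $t$ and $(X')^N$ in both. The first
vector yields the encoder, and the second yields the ideal experiment.
\end{IEEEproof}

\emph{Proof of Theorem~\ref{the:main}:}
The rate is given by Lemma~\ref{lem:rate}. In the ideal experiment $\bx$ has
expected distortion at most $D$. By \eqref{eq:PH} and the union bound, the
decoder fails to return $\bx$ with probability at most $kN\delta_N$. The
distortion per letter is bounded, so Lemma~\ref{lem:TV} shows that its average
over $t$ is at most $D+O(N^{-b})$. Some fixed $t$ does at least as well.
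\hfill$\blacksquare$

\section{Successive Cancellation in Almost Polynomial Time}\label{sec:SC}
\subsection{Encoded Operators}
A unitary circuit $\mathsf U$ \emph{encodes} the operator $A=\Pi'\mathsf U\Pi$.
Here $\Pi$ and $\Pi'$ project onto sets of computational basis states, and the
circuits that recognize these sets count towards the size. Encoded operators are
contractions. We use four standard facts, for the first two of which see
\cite{GSLW19}.

(E1) Encoded operators can be multiplied, tensored, replaced by their adjoints,
and combined in convex combinations. The row $[A_1\ A_2]/\sqrt2$ and the
corresponding column can be encoded too. The size is at most a constant times the
sum of the sizes. A circuit that encodes $A_j$ when an extra register holds $j$
encodes $\bigoplus_jA_j$. A diagonal contraction with computable entries is
encoded by a controlled rotation.

(E2) Let $p$ be an even or odd real polynomial of degree $d$ with $|p|\le1$ on
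$[-1,1]$. Let $p(A)$ be obtained by applying $p$ to the singular values of $A$;
for even $p$ this means $p(\sqrt{A^\dagger A})$. Then $p(A)$ is encoded with
$O(d)$ uses of the circuit for $A$ and its inverse. The required angles are
computable in polynomial time \cite{Haa19}.

(E3) Let $f:[-1,1]\to[-1,1]$ be even or odd. If $f$ is $\Lambda$-Lipschitz, a
polynomial as in (E2) of degree $O(\Lambda/\epsilon)$ approximates it to within
$\epsilon$, by Jackson's theorem. Call $f$ \emph{smooth} if
$\|f^{(m)}\|_\infty\le C^{m+1}(m!)^2$ for some $C$ and all $m$. For a fixed smooth
$f$, degree $O(\log^2(1/\epsilon))$ suffices, by the decay of its Chebyshev
coefficients. This class contains the cutoff functions built from $e^{-1/x}$, and
is closed under products and under composition with analytic functions.

(E4) For $p$ as in (E2) and contractions $A,A'$,
\begin{align*}
\|p(A)-p(A')\|\le2d^3\|A-A'\|.
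\end{align*}
Indeed, we may pass to Hermitian dilations. The Chebyshev coefficients of $p$ are
at most two in absolute value, and the three-term recurrence shows that the $j$th
Chebyshev polynomial is $j^2$-Lipschitz on Hermitian contractions.

\subsection{Representations}
\begin{definition}[Representation and Volume]
A \emph{representation} of an operator $\sigma\ge0$ on $\cH$ is a triple
$(M,E,\cS)$ with the following properties. The map $M:\cD\to\cH$ is a
contraction. The operator $E$ on $\cD$ is diagonal, with integer entries called
\emph{labels}. The subspace $\cS\subseteq\cD$ is invariant under $E$, and $M$
vanishes on $\cS^\perp$. Finally,
\begin{align*}
\sigma=M4^{-E}M^\dagger.
\end{align*}
The \emph{volume} is $\vol=\tr(4^{-E}P_\cS)$, where $P_\cS$ projects onto $\cS$.
\end{definition}

Labels will always be readable from a register with $O(\log N)$ bits. The
subspace $\cS$ is used only in the analysis. The volume is at least $\tr\sigma$,
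and their ratio measures how small the mantissa has become.

A fixed operator has a representation of volume at most $4\tr\sigma$. Take $\cS$
to be its support. Give each eigenvalue $\lambda>0$ the label $e$ with
$4^{-e-1}<\lambda\le4^{-e}$, and the mantissa $2^e\sqrt\lambda$.

Representations of $\sigma_1,\dots,\sigma_4$ give one of the operator
\eqref{eq:gate}:
\begin{align}
M&=\tfrac12[M_1\otimes M_2\ \ M_3\otimes M_4],\nonumber\\
E&=(E_1+E_2-1)\oplus(E_3+E_4-1),\label{eq:raw}\\
\vol&=4(\vol_1\vol_2+\vol_3\vol_4).\nonumber
\end{align}
Here $\cS=(\cS_1\otimes\cS_2)\oplus(\cS_3\otimes\cS_4)$.

We next regularize a representation. For $K\ge1$ define the maps from $\cD$ to
$\cH\oplus\cD$
\begin{align*}
S=\begin{bmatrix}M\\K^{-1}\end{bmatrix},\qquad \hY=S\,2^{-E},
\end{align*}
and put $\hs=\hY\hY^\dagger$ and $\Omega=\hY^\dagger\hY$. Let
$\iota:\cH\to\cH\oplus\cD$ be the inclusion and $Y=M2^{-E}$. Then
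\begin{align}\label{eq:corner}
\iota^\dagger\hs\iota=YY^\dagger=\sigma.
\end{align}
The map $\hY$ sends $\cS$ into $\cH\oplus\cS$ and $\cS^\perp$ into
$0\oplus\cS^\perp$. So $\cH\oplus\cS$ is invariant under $\hs$. The restriction
$\hs_\cS$ of $\hs$ to this subspace satisfies
\begin{align}
\tr\hs_\cS&=\tr\sigma+K^{-2}\vol,\label{eq:trace}\\
\|\hY P_\cS-\iota Y\|_2^2&=K^{-2}\vol.\label{eq:close}
\end{align}
Since $K^{-2}\le S^\dagger S\le2$, a bound $\|E\|\le E_0$ places the nonzero
eigenvalues of $\hs$ in
\begin{align}\label{eq:range}
[K^{-2}4^{-E_0},\ 2\cdot4^{E_0}].
\end{align}

The operator $\hs$ is very badly conditioned. Nevertheless, its resolvent at any
scale is easy to implement.

\begin{lemma}[Resolvents at All Scales]\label{lem:res}
For $s>0$ let
\begin{align*}
R_s=\hs(\hs+s^2)^{-1},\qquad Q_s=s(\Omega+s^2)^{-1}\hY^\dagger.
\end{align*}
Both $R_s/(4K^2)$ and $Q_s/(4K^2)$ can be encoded to accuracy $\epsilon$, with
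$s$ specified by a register. The number of uses of the encoding of $M$ is
$O(\log^2(1/\epsilon))$ if $K$ is a constant, and $(K/\epsilon)^{O(1)}$ in
general.
\end{lemma}
\begin{IEEEproof}
Let $C=(1+s^24^E)^{-1/2}$, an explicit diagonal contraction, and
\begin{align*}
L=CS^\dagger SC+1-C^2.
\end{align*}
Then $K^{-2}\le L\le2$, whatever the value of $s$. Moreover,
\begin{align*}
\Omega+s^2=2^{-E}(S^\dagger S+s^24^E)2^{-E}=2^{-E}C^{-1}LC^{-1}2^{-E}.
\end{align*}
Using $R_s=\hY(\Omega+s^2)^{-1}\hY^\dagger$ and $s2^EC=(1-C^2)^{1/2}$, we obtain
\begin{align*}
R_s=SCL^{-1}CS^\dagger,\qquad Q_s=(1-C^2)^{1/2}L^{-1}CS^\dagger.
\end{align*}
By (E1) we can encode $S/\sqrt2$ and $L/3$. Apply (E2) and (E3) to $L/3$, with an
odd function that equals $1/(6K^2x)$ on $[K^{-2}/3,2/3]$ and vanishes near zero.
This encodes $L^{-1}/(2K^2)$. The rest is (E1).
\end{IEEEproof}

\begin{lemma}[Renormalization]\label{lem:flat}
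Let $K$ be a constant and let $(M,E,\cS)$ represent $\sigma$, with
$\|E\|\le E_0=N^{O(1)}$. There is a representation $(M',E',\cS')$ of the same
operator $\sigma$ with $\|E'\|\le2E_0+O(1)$ and
\begin{align*}
\vol'\le80\,(\tr\sigma+K^{-2}\vol).
\end{align*}
The map $M'$ is encoded to accuracy $\epsilon$ with $(\log(N/\epsilon))^{O(1)}$
uses of the encoding of $M$ and as many other gates.
\end{lemma}
\begin{IEEEproof}
Fix a smooth nondecreasing function $\theta$ that equals $0$ on $(-\infty,0]$ and
$\pi/2$ on $[1,\infty)$. For $\lambda>0$ write $x=\log_4(1/\lambda)$, and for
integer $e$ put
\begin{align*}
g_e(\lambda)=\sin\theta(x-e)\,\cos\theta(x-e-1).
\end{align*}
Set $g_e(0)=0$. Then $g_e$ vanishes outside $(4^{-e-2},4^{-e})$, and
$\sum_eg_e(\lambda)^2=1$ for $\lambda>0$.

By \eqref{eq:range} there is a power of two $E_1\le2E_0+O(1)$ such that
$|x|\le E_1-2$ for every nonzero eigenvalue of $\hs$. The new domain consists of
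one copy of $\cH\oplus\cD$ for each integer $e\in[-E_1,E_1)$. On this copy let the
label be $e-1$, and let $M'$ act as
\begin{align*}
M'_e=2^{e-1}\,\iota^\dagger\,\hs^{1/2}g_e(\hs).
\end{align*}

\emph{The representation.} Since $4^e\lambda\le1$ on the support of $g_e$, we have
$\sum_eM'_eM_e'^\dagger\le1$. By \eqref{eq:corner},
\begin{align*}
\sum_e4^{-(e-1)}M'_eM_e'^\dagger=\iota^\dagger\hs\iota=\sigma.
\end{align*}

\emph{The volume.} In copy $e$, let $\cS'$ be the range of $g_e(\hs_\cS)$. The map
$M'_e$ vanishes on its orthogonal complement, because $0\oplus\cS^\perp$ is
invariant under $\hs$ and is annihilated by $\iota^\dagger$. An eigenvalue
$\lambda$ of $\hs_\cS$ is counted for at most two consecutive values of $e$, and
the smaller of them has $4^{-e}<16\lambda$. Its contribution to the volume is thus
at most $4(16+4)\lambda$. Now use \eqref{eq:trace}.

\emph{The circuit.} We encode $M'^\dagger$ by a coherent binary search for $e$,
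which writes one bit of $e+E_1$ per step. The bits written so far determine an
integer threshold $j$. The step appends one bit by means of the isometry
\begin{align}\label{eq:step}
\ket{0}\otimes\cos\theta(\hat x-j)+\ket{1}\otimes\sin\theta(\hat x-j),
\end{align}
where $\hat x=\log_4(1/\hs)$ is taken to be $+\infty$ on the kernel. The bit $1$
stands for $e\ge j$.

All these operators commute. Consider an eigenvalue $\lambda>0$ and the search
path that ends at $e$. If $g_e(\lambda)\neq0$, the thresholds $e$ and $e+1$
together contribute the amplitude $g_e(\lambda)$. In this case $e<x<e+2$, so all
other thresholds on the path contribute the factor one. As
$\sum_eg_e(\lambda)^2=1$, no amplitude is left for other paths. After
$O(\log N)$ steps we have therefore applied $\sum_e\ket{e}\otimes g_e(\hs)$ on
the support of $\hs$, with no other record of the search.

It remains to realize the individual steps. Take $s=2^{-j}$. The eigenvalue of
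$R_s$ that corresponds to $\lambda$ is $r=\lambda/(\lambda+4^{-j})$, and
$x-j=\log_4((1-r)/r)$. So the two entries of \eqref{eq:step} are fixed smooth
functions of $R_s$, constant for $r\le1/5$ and for $r\ge1/2$. Extend them to even
functions. Lemma~\ref{lem:res} and (E1)--(E3) then encode one half of the
isometry \eqref{eq:step}. The polynomial $3z-4z^3$ maps $1/2$ to $1$ and restores
the full isometry. Hence no normalization is lost along the search.

Finally, controlled on $e$, apply $h(R_{2^{-e}})$. Here $h$ is smooth and even,
is bounded by one, vanishes near zero, and equals $\frac12\sqrt{r/(1-r)}$ on
$[1/17,1/2]$. This multiplies by $2^{e-1}\sqrt\lambda$ on the support of $g_e$,
and it annihilates the kernel of $\hs$. Preceded by $\iota$, the whole product is
$M'^\dagger$.

There are $O(\log N)$ factors. Each comes from at most three nested applications
of (E2), of degree $(\log(N/\epsilon))^{O(1)}$.
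\end{IEEEproof}

\begin{lemma}[Circuits for All Prefixes]\label{lem:all}
Every $\sigma(w)$ has a representation with labels of size $O(N^2)$ and volume at
most $\kappa\tr\sigma(w)$, where $\kappa=160$. Its map $M$ is encoded to accuracy
$2^{-(\log N)^2/2}$ by a circuit of size $N^{O(\log\log N)}$, which can be
computed from $w$ in the same time.
\end{lemma}
\begin{IEEEproof}
At each gate of the formula, apply \eqref{eq:raw} and then Lemma~\ref{lem:flat}
with $K=2\kappa$. Suppose that the four inputs have volume at most $\kappa$ times
their trace, as the leaves do. Then \eqref{eq:raw} has volume at most
$4\kappa^2\tr\sigma$, and renormalization brings this down to
$80(1+1)\tr\sigma=\kappa\tr\sigma$. The bound on the labels is multiplied by
four, plus a constant, at each level. So it ends at $O(4^n)$.

These representations are exact, and we now compare the circuits with them. Carry
out every approximation to accuracy $\epsilon=2^{-(\log N)^2}$. Let $T_m$ be the
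largest circuit size at level $m$. Let $\epsilon_m$ be the largest distance, in
operator norm, between an encoded operator at level $m$ and the exact $M$. The
circuit of Lemma~\ref{lem:flat} is a product of $O(\log N)$ contractions, each a
composition of boundedly many polynomials of polylogarithmic degree. By (E4)
there is $P=(\log N)^{O(1)}$ with
\begin{align*}
T_m\le P(T_{m-1}+1),\qquad\epsilon_m\le P(\epsilon_{m-1}+\epsilon).
\end{align*}
Since $(2P)^n=N^{O(\log\log N)}$, both claims follow for large $N$.
\end{IEEEproof}

\subsection{The Measurement}
\begin{lemma}[A Nearly Optimal Test]\label{lem:test}
Let $\sigma_0=\sigma(w0)$ and $\sigma_1=\sigma(w1)$. A circuit of size
$N^{O(\log\log N)}$, computable from $w$, performs a test $T_w$ with
\begin{align*}
\err(T_w)\le4P_e(\sigma_0,\sigma_1)+\delta_N\tr(\sigma_0+\sigma_1).
\end{align*}
\end{lemma}
\begin{IEEEproof}
Take the representations of Lemma~\ref{lem:all}. Combine them as
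$M=\frac12[M_0\ M_1]$, with all labels lowered by one. This represents
$\sigma_0+\sigma_1$ with volume at most $4\kappa\tau$, where
$\tau=\tr(\sigma_0+\sigma_1)$. Let $\Pi_0$ and $\Pi_1$ project onto the two parts
of the domain, so that $\sigma_v=Y\Pi_vY^\dagger$.

This time regularize with a large parameter, $K^2=96\kappa/\delta_N$. Consider
the isometry $Z=\hY\Omega^{-1/2}$ and the test $\hat T=Z\Pi_0Z^\dagger$ on
$\cH\oplus\cD$.

\emph{The error.} On $\cH\oplus\cS$, the test $\hat T$ is the pretty good
measurement for the pair $\hY P_\cS\Pi_v\hY^\dagger$, $v=0,1$. Its error on that
pair is at most twice the optimal one \cite{BaK02}. For any test $T$, the square
root of the error on a pair $G\Pi_vG^\dagger$ equals
\begin{align*}
\big(\|(1-T)^{1/2}G\Pi_0\|_2^2+\|T^{1/2}G\Pi_1\|_2^2\big)^{1/2},
\end{align*}
which is $1$-Lipschitz in $G$. By \eqref{eq:close}, the operators $\hY P_\cS$ and
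$\iota Y$ are at distance $\xi$, where $\xi^2\le4\kappa\tau/K^2$. We use this once
for the optimal test and once for $\hat T$. The error of
$\iota^\dagger\hat T\iota$ on $\sigma_0,\sigma_1$ is then at most
\begin{align*}
\big(\sqrt2(\sqrt{P_e}+\xi)+\xi\big)^2\le4P_e+12\xi^2
\le4P_e+\tfrac12\delta_N\tau.
\end{align*}

\emph{The circuit.} We have
\begin{align*}
Z^\dagger=\Omega^{-1/2}\hY^\dagger=\frac2\pi\int_{-\infty}^{\infty}Q_{\exp(u)}\,du.
\end{align*}
A singular value $y$ of $\hY$ contributes $1/(2\cosh(u-\ln y))$ to the integrand,
and $|\ln y|=O(N^2)$ by \eqref{eq:range}. So a Riemann sum with $N^{O(1)}$ terms
approximates the integral to any given inverse polynomial accuracy.

By Lemma~\ref{lem:res} and (E1) we can thus encode $Z^\dagger/\beta$, for a known
$\beta=N^{O(1)}$. Its nonzero singular values all equal $1/\beta$. Applying (E2)
and (E3) with the odd extension of $\min(\beta z,1)$ encodes $Z^\dagger$. Run this
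circuit on the embedded input, and answer $0$ if the result lies in the range of
$\Pi_0$ with all flags indicating success. The test performed approximates
$\iota^\dagger\hat T\iota$.

In total we use the encoding of $M$ only $N^{O(1)}$ times, and by (E4) its error
is amplified by at most $N^{O(1)}$. Hence the test can be made accurate to
$\delta_N/2$ in operator norm.
\end{IEEEproof}

\emph{Proof of Theorem~\ref{the:SC}:}
Determine the bits in order. If $i\in\cB(X;B)$, the bit is given. Otherwise let
$w$ be the bits found so far. Run the circuit for $T_w$ unitarily on fresh
ancillas, measure the answer, and run the circuit backwards. Each such step is a
projective measurement on the extended system.

Fix $\bx$, and let $\psi$ purify the conditional state of everything else. Let
$\Pi^{(i)}$ be the projector of the correct outcome at step $i$, given the correct
history. Put $\epsilon_i(\bx)=\|(1-\Pi^{(i)})\psi\|^2$. By the triangle
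inequality, the product of these projectors moves $\psi$ by at most
\begin{align}\label{eq:zeta}
\zeta(\bx)=\sum_{i\notin\cB(X;B)}\sqrt{\epsilon_i(\bx)}.
\end{align}
So the failure probability is at most $2\zeta(\bx)$, and the disturbance is
$O(\zeta(\bx))$.

The mean of $\epsilon_i$ is $\sum_w\err(T_w)$. By Lemma~\ref{lem:test} and
\eqref{eq:PH}, it is at most $5\delta_N$. By Jensen's inequality, the mean of
$\zeta$ is at most $kN\sqrt{5\delta_N}=O(N^{-2b})$.

Finally, deferring the measurements and running the classical control reversibly
gives a unitary circuit, with polynomial overhead.\hfill$\blacksquare$

\section{Beyond Source Coding}\label{sec:beyond}
\subsection{Classical-Quantum Channels}
A cq channel maps a letter $x$ to a state $\omega_x$ of $B$. Its capacity is the
Holevo information $\chi=\max I(X;B)$ \cite{Hol98,ScW97}. To handle non-uniform
inputs we use randomized rounding, in the form given in \cite{HoY13}.

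\begin{theorem}[Optimality for cq Channels]\label{the:channel}
For every cq channel with finite input alphabet and finite-dimensional output,
and every $b>0$, there are $\gamma>0$ and polar codes of length $N$ with rate at
least $\chi-O(N^{-\gamma})$ and average block error probability $O(N^{-2b})$. The
encoder is classical and uses $O(N\log N)$ arithmetic operations. The decoder is a
quantum circuit of size $N^{O(\log\log N)}$.
\end{theorem}
\begin{IEEEproof}
Let $(X;B)$ be the source induced by an optimal input distribution, and let
\begin{align*}
\cI=\{i:H(U_i\,|\,U_0^{i-1})\ge1-\delta_N\}\setminus\cB(X;B).
\end{align*}
By \eqref{eq:bad} and \eqref{eq:high}, $|\cI|\ge N\chi-O(N^{1-\gamma})$.

The encoder places uniform message bits in $\cI$. It draws every other $U_i$ from
its conditional law given $U_0^{i-1}$, using randomness shared with the receiver.
The telescoping bound of \cite{KoU10} shows that the law of the transmitted word
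differs from the i.i.d.\ law by at most
\begin{align*}
\sum_{i\in\cI}\mathbb E\big|\tfrac12-\Pr(U_i=0\,|\,U_0^{i-1})\big|
\le kN\sqrt{\delta_N}
\end{align*}
in total variation. The inequality is Pinsker's.

The receiver recomputes the bits outside $\cI$ from the earlier bits and the
shared randomness. It finds the bits in $\cI$ with the tests $T_w$. Given $\bx$,
it fails with probability at most $\min(1,2\zeta(\bx))$, with $\zeta$ as in
\eqref{eq:zeta}. The mean of this bound is $O(N^{-2b})$ under the i.i.d.\ law,
and hence also under the true one. Some fixed value of the shared randomness does
at least as well.
\end{IEEEproof}

Applied to an optimal ensemble of input states, this attains the product-state
classical capacity of any finite-dimensional quantum channel.

\subsection{Wyner-Ziv Problem with Quantum Side Information}
Now let the source be $\ket{\phi}_{RAB}$, with $B$ held by the decoder. The task
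is to convey the outcome $X$ of a measurement $\{\Lambda_x\}$ on $A$ while
preserving its correlation with $R$ and $B$. The rate $I(X;R|B)$ was shown to be
achievable by random coding in \cite{WHBH12}.

\begin{theorem}[Quantum Side Information]\label{the:WZ}
For every $b>0$ there are $\gamma>0$ and nested polar codes of rate
$I(X;R|B)+O(N^{-\gamma})$ with the following property. If the frozen vector is
uniform and known to both parties, then the joint state of the decoder's output,
$R^N$ and $B^N$ is within trace distance $O(N^{-b})$ of the state obtained by
measuring $\{\Lambda_x\}$ on each copy. Encoder and decoder have size
$N^{O(\log\log N)}$.
\end{theorem}
\begin{IEEEproof}
Use the encoder of Section~\ref{sec:proof}, with $RB$ in place of $R$ and with
$F'=\cB(X;B)$. The first claim of Lemma~\ref{lem:rate} again gives
$F\subseteq F'$. The rate is therefore $H(X|B)-H(X|RB)+O(N^{-\gamma})$, as
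claimed. The decoder applies Theorem~\ref{the:SC}. In the ideal experiment it
recovers $\bx$ and disturbs the state by $O(N^{-2b})$. Lemma~\ref{lem:TV}
transfers this to the actual encoder.
\end{IEEEproof}

The decoder may then process each pair $(X,B)$ as it likes. For a bounded
distortion measure the frozen vector can be fixed by averaging, as before.

\section{Complexity Versus Gap}
Let $g$ be the gap between the rate and the limit, and let the excess distortion
or the error probability be of order $g$ as well. We compare the schemes that
apply to general mixed states.

\emph{Random Codes:} A blocklength of about $g^{-2}$ suffices, up to logarithmic
factors. Generic implementations of the measurement are exponential in the
blocklength, so the complexity is $\exp(\mathrm{poly}(1/g))$.

\emph{Concatenated Codes:} An outer code makes the dependence on the total length
polynomial. The inner block must still be close to the limit, so the complexity
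per letter remains $\exp(\mathrm{poly}(1/g))$.

\emph{Polar Codes:} Take $b=1$ and $N=O(g^{-1/\gamma})$. By
Theorems~\ref{the:main}, \ref{the:channel} and~\ref{the:WZ}, the total complexity
is
\begin{align*}
(1/g)^{O(\log\log(1/g))}.
\end{align*}

\section{Discussion and Future Work}
The obvious question is whether the exponent $O(\log\log N)$ can be made
constant. Each level of our recursion costs a polylogarithmic factor, for two
separate reasons. One is the degree of the approximating polynomials. The other
is the binary search for the label. A polynomial-size decoder along these lines
would have to remove both.

We have not tried to optimize $\gamma$, and the circuits are far from practical.
For commuting states the classical algorithm of \cite{KoU10} is of course much
faster.

The polar codes of \cite{ReW14} for private and quantum communication are built
from cq decoders for the amplitude and the phase. Theorem~\ref{the:SC} supplies
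such decoders. We have not worked out the resulting finite-length statements.

Finally, Section~\ref{sec:SC} uses nothing about polar codes except that
$\sigma(w)$ is given by a formula of logarithmic depth in sums and tensor
products. The same method distinguishes any two states that are described in this
way.

\appendix
We prove \eqref{eq:PH}, \eqref{eq:bad} and \eqref{eq:high}. The speed of
polarization for cq channels was studied in \cite{HiR18}, where a subexponential
bound on the blocklength was obtained. A polynomial bound follows from the
criterion of \cite{BGNRS22} if one takes two polarization steps at a time.

Plane $p$ is a binary source whose side information consists of $B$ and the
earlier planes. The entropies of these sources add up to $H(X|B)$. So it is
enough to consider $k=1$.

For a binary cq source put $H=H(X|B)$, $P=P_e(\rho_0,\rho_1)$ and
\begin{align*}
T=\|\rho_0-\rho_1\|_1=1-2P,\qquad Z=2\|\rho_0^{1/2}\rho_1^{1/2}\|_1.
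\end{align*}
The entropy $H$ is at least the min-entropy $-\log(1-P)$. Together with the
inequalities of Fano and Pinsker \cite{Tom16}, this gives
\begin{align}\label{eq:HP}
P\le H\le h_2(P),\qquad\tfrac12T^2\le1-H\le2T,
\end{align}
where $h_2$ is the binary entropy function. The first inequality, applied to the
source $(U_i;U_0^{i-1}B^N)$, is \eqref{eq:PH}. We also need the bounds
$2P\le Z\le2\sqrt P$ \cite{ANSV08}.

From two independent copies form the sources
\begin{align*}
(X_1\oplus X_2;B_1B_2)\quad\text{and}\quad(X_2;B_1B_2,X_1\oplus X_2),
\end{align*}
marked by $-$ and $+$. The chain rule gives $H^-+H^+=2H$, and direct calculation
gives $T^-=T^2$ and $Z^+=Z^2$. Choosing the signs at random defines a martingale
of entropies. After $n$ steps its value is $H^{(i)}$ for a uniformly random $i$.

\begin{theorem}[Strong Polarization \cite{BGNRS22}]\label{the:strong}
Let $(Y_t)$ be a martingale with values in $[0,1]$ and the following two
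properties.
\begin{itemize}
\item[(i)] For each $\tau>0$, the conditional variance of $Y_{t+1}$ is bounded
below by a positive constant whenever $Y_t\in(\tau,1-\tau)$.
\item[(ii)] There is $\alpha>0$ such that for each $c$ there is $\tau>0$ for
which $Y_t\le\tau$ implies $\Pr(Y_{t+1}\le Y_t/c\,|\,Y_t)\ge\alpha$. The same
holds for $1-Y_t$.
\end{itemize}
Then for each $\mu>0$ there is $\nu<1$ such that
$\Pr(\mu^t<Y_t<1-\mu^t)=O(\nu^t)$.
\end{theorem}

\begin{lemma}[Local Polarization]\label{lem:local}
The entropy martingale, observed after every second step, satisfies (i) and (ii),
with constants that do not depend on the source.
\end{lemma}
\begin{IEEEproof}
The bounds above give $P^{++}\le Z^4/2\le8P^2\le8H^2$. Hence, for small $H$,
\begin{align*}
H^{++}\le h_2(8H^2)=o(H).
\end{align*}
At the other end, $1-H^{--}\le2T^4\le8(1-H)^2$. This is (ii) with $\alpha=1/4$.

For (i) we use the Kaimanovich-Vershik argument \cite{KaV83}. Take independent
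copies and let $\Sigma_m=X_1\oplus\dots\oplus X_m$. Condition throughout on all
the systems $B_j$, and let $H_m$ be the entropy of $\Sigma_m$. By strong
subadditivity,
\begin{align*}
H_{m+1}-H_m&=I(X_{m+1};\Sigma_{m+1})\\
&\le I(X_{m+1};\Sigma_{m+1},X_1,\dots,X_{m-1})\\
&=H^--H.
\end{align*}
Suppose that $H\in(\tau,1-\tau)$. By \eqref{eq:HP}, $T$ is bounded away from one
in terms of $\tau$, and $1-H_m\le2T^m$. So there is $m=m(\tau)$ with
$H_m\ge1-\tau/2$. It follows that $H^--H\ge\tau/(2m)$. The variance of two steps
is at least that of the first.
\end{IEEEproof}

Apply Theorem~\ref{the:strong} with $t=n/2$ and $\mu=4^{-4b-2}$, so that
$\mu^t=\delta_N$. For some $\gamma\in(0,1)$, only a fraction $O(N^{-\gamma})$ of
the $H^{(i)}$ lie strictly between $\delta_N$ and $1-\delta_N$. Their average is
$H(X|B)$, and \eqref{eq:bad} and \eqref{eq:high} follow.

\end{document}
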